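\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}

\title{The frog model on the ternary tree is recurrent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the frog model, particles sleep on the vertices of a graph until an active particle finds them, and then they perform simple random walks. With one particle per vertex of the rooted $d$-ary tree, Hoffman, Johnson and Junge proved recurrence for $d=2$ and transience for $d\ge5$, and they conjectured recurrence for $d=3$. We prove that this is so. The proof also gives recurrence on the ternary tree for some initial distributions with mean less than one.
\end{abstract}

\section{Introduction}

The frog model is a growing system of random walks on a rooted graph. It starts with one active particle at the root and some sleeping particles on the other vertices. Each active particle performs an independent simple random walk and wakes all the particles at the vertices it visits. The particles are known as frogs. Unless we say otherwise, there is exactly one sleeping frog on each nonroot vertex.

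The model is \emph{recurrent} if the root receives infinitely many visits, and \emph{transient} otherwise. Telcs and Wormald \cite{TW} proved that it is recurrent on $\mathbb Z^d$ in every dimension. The question for the $d$-ary tree, where every vertex has $d$ children, was raised in \cite{AMP} and again in \cite{Popov}. Hoffman, Johnson and Junge \cite{HJJ1} proved recurrence for $d=2$ and transience for $d\ge5$. Rosenberg \cite{Ros} extended recurrence to the tree whose generations alternate between three and two children. Recurrence on bushier trees has been proved by adding frogs, for instance by placing a Poisson number with large mean on each vertex \cite{HJJ2,JJlog,MR}.

This leaves the question of whether a single frog per vertex is enough on the ternary tree. On the evidence of simulations, \cite[Conjecture~2]{HJJ1} predicts recurrence for $d=3$ and transience for $d=4$. We prove the recurrence statement.

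\begin{theorem}\label{thm:main}
The frog model on the ternary tree with one sleeping frog per vertex is almost surely recurrent.
\end{theorem}

Johnson and Rolla \cite{JR} showed that the $d$-ary tree admits transient i.i.d.\ initial conditions with arbitrarily large mean. Thinning such a distribution preserves transience. So on the ternary tree, density one gives recurrence when the frogs are spread evenly and can give transience when they are clumped. We prove Theorem~\ref{thm:main} in \S\ref{sec:proofs}. In \S\ref{sec:more} we extend it to the $4$-regular tree and to random initial conditions, including some with mean less than one. We do not treat $d=4$ or the rate at which the root is visited.

Two earlier ideas enter the proof. The first is the bootstrap of \cite{HJJ1}, which improves a Poisson bound on a generating function by a fixed amount at each step; see \cite{JJorder} for the underlying stochastic order. The second comes from the theory of epidemics. We explore backward from the event of interest, as is done with susceptibility sets \cite{BN}, and we encode the exploration by exponential thresholds, as in Sellke's construction \cite{Sellke}. What is new is the bound being bootstrapped, which keeps track of how many walkers enter a subtree and whether they come back. The resulting inequality is proved in closed form, and its constants can be checked with a pocket calculator.

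\section{Proofs}\label{sec:proofs}

Timing plays no role in what follows. A frog wakes if and only if there is a finite chain of walkers, beginning with an initially active one and ending with that frog, in which each wakes the next.

Let $T$ be a ternary tree with top vertex $v$, and give $v$ a parent $p$. From a vertex of $T$, a walk steps to each of the four neighbors with probability $1/4$. From $p$ it steps to $v$ with probability $1/4$, and otherwise it \emph{exits} and is removed. Each exit is independently declared \emph{fatal} with probability $\delta$.

A walk from a vertex of $T$ ever reaches the parent of that vertex with probability $1/3$. Hence a walk from $p$ eventually exits with probability $(3/4)/(1-1/12)=9/11$, and it is fatal with probability
\[
y=\tfrac9{11}\,\delta\in[0,\tfrac9{11}].
\]
We use $y$ as the parameter in place of $\delta$.

An \emph{excursion} into $T$ is a walk from $v$ conditioned to hit $p$ and stopped there. An \emph{escape} into $T$ is a walk from $v$ conditioned never to hit $p$. In the \emph{basic model}, every vertex of $T$ holds one sleeping frog, and we send in $k$ escapes and $l$ excursions, all independent. We call these $k+l$ walkers \emph{visitors}. The outcome is \emph{safe} if no awakened frog is fatal. Let $\Phi_{k,l}(y)$ be the probability of a safe outcome. It is nonincreasing in $k$ and in $l$.

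Put $\Theta_k=\frac13\,4^{-k}$. For $M\ge0$, let $H(M)$ be the statement
\[
\Phi_{k,l}(y)\le\Theta_k+(1-\Theta_k)e^{-My}
\qquad\text{for all }(k,l)\ne(0,0)\text{ and }y\in[0,\tfrac9{11}].
\]

The proof for the binary tree in \cite{HJJ1} erases the loops from all paths and lets only one frog into each subtree. The statement $H(M)$ retains two effects that are discarded there. Excursions wake frogs, and a second escape wakes frogs that the first one missed. The term $\Theta_k$ accounts for the latter effect. The theorem rests on the following step.

\begin{lemma}\label{lem:boot}
If $H(M)$ holds, then so does $H(M+0.003)$.
\end{lemma}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:boot}]
The statement $H(0)$ is trivial, so $H(M)$ holds for arbitrarily large $M$. Let $N$ be the number of exits in the basic model with a single escape. Then $\E(1-\delta)^N\le\Theta_1=1/12$ for every $\delta>0$. Letting $\delta\to0$ gives $\P[N=\infty]\ge11/12$.

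Now consider the frog model on the ternary tree. The initial frog tends to infinity along a ray $v_0,v_1,\ldots$ from the root. Let $\mathcal F_n$ be generated by its path up to its last step from $v_{n-1}$ to $v_n$, together with the paths of the frogs sleeping at depth less than $n$. Given $\mathcal F_n$, the rest of the initial frog's path is an escape into the subtree of $v_n$. The frogs in that subtree have independent, unconditioned paths.

For $n\ge2$, stop each of these frogs when it first steps from $v_{n-1}$ to a neighbor other than $v_n$. This produces the basic model, and every frog woken in it is also woken in the frog model. With conditional probability at least $11/12$, infinitely many awakened frogs exit. Their continuations are independent, and each reaches the root with probability at least $3^{-n}$. Therefore
\[
\P[\text{recurrence}\mid\mathcal F_n]\ge11/12\qquad\text{for all }n\ge2.
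\]
The $\sigma$-fields $\mathcal F_n$ increase to the $\sigma$-field of all the paths. By L\'evy's zero-one law, the model is recurrent almost surely.
\end{proof}

To prove Lemma~\ref{lem:boot}, we replace the three subtrees below $v$ by simpler objects. Fix $M>0$. Let $w$ be a child of $v$, with subtree $T_w$. To \emph{replace $T_w$ by a nest}, remove its frogs but keep its vertices, so that walkers still move through it. The nest holds a $\mathrm{Poisson}(M)$ number of frogs, which wake and start walking from $v$ if the nest is opened. Independently of this number, the nest has one of two types.
\begin{itemize}
\item With probability $2/3$ it has type $A$. Then any walker that steps into $T_w$ opens it.
\item With probability $1/3$ it has type $B$. Then only walkers that eventually remain in $T_w$ can open it, and each of them does so independently with probability $3/4$.
\end{itemize}
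Thus, for $(k,l)\neq(0,0)$, a nest stays closed after $k$ escapes and $l$ excursions into $T_w$ with probability $\Theta_k$.

\begin{lemma}\label{lem:replace}
Assume $H(M)$. In the basic model with at least one visitor, replacing the three subtrees below $v$ by independent nests does not decrease the probability of a safe outcome.
\end{lemma}

\begin{proof}
We replace the subtrees one at a time. Consider the replacement of $T_w$. Each of the other two subtrees may hold its original frogs or a nest.

Call a walker an \emph{outsider} if it does not come from $T_w$ or from the nest at $w$. The outsiders are the visitors, the frog at $v$, and the frogs of the other two subtrees or nests. Let $\mathcal G$ record the types and sizes of the other nests and the following data for each outsider, whether or not it wakes:
\begin{itemize}
\item its path, with each portion inside $T_w$ replaced by the label ``excursion'' or ``escape'';
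\item whether it is fatal, and which of the other nests it opens.
\end{itemize}
Then $\mathcal G$ determines the process in which $T_w$ is empty. By the Markov property, the omitted portions are conditionally independent excursions and escapes into $T_w$. This is true for the visitors too, since their conditioning depends only on the recorded data.

If the process with $T_w$ empty is unsafe, then so are both of the processes we are comparing. Suppose it is safe. Let $k'$ and $l'$ count the escapes and excursions into $T_w$ made by its awakened walkers. If $k'=l'=0$, both processes are safe, so suppose otherwise.

Follow a frog from $T_w$, or from the nest at $w$, until it first steps from $v$ to a neighbor other than $w$. Up to that step it moves as in the basic model on $T_w$, with $v$ in the role of $p$ and that step as the exit. Call its continuation \emph{dangerous} if it is fatal, or if it starts a chain of wakings among outsiders that ends in a fatal walker. Given $\mathcal G$, the continuations are independent of each other and of everything in that basic model. Each is dangerous with the same $\mathcal G$-measurable probability $\delta'$. Put $y'=9\delta'/11$.

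Suppose $T_w$ holds its original frogs. A safe outcome requires that no frog woken in this basic model have a dangerous continuation. The conditional probability of safety is therefore at most
\[
\Phi_{k',l'}(y')\le\Theta_{k'}+(1-\Theta_{k'})e^{-My'}.
\]
If $k'$ or $l'$ is infinite, this bound follows by monotonicity, with $\Theta_\infty=0$.

Suppose instead that $T_w$ is a nest. Nothing new wakes until the nest opens, so it stays closed with probability exactly $\Theta_{k'}$, and in that case the outcome is safe. Once it is open, further entries into $T_w$ have no effect. The outcome is then safe precisely when none of its frogs has a dangerous continuation, which has probability $e^{-My'}$. The conditional probability of safety thus equals the right side of the last display.
\end{proof}

We now compute with three nests. A set of nests containing $i$ of type $A$ and $j$ of type $B$ is said to have \emph{state} $\sigma=A^iB^j$. Fix such a set. Let $u_\sigma$ be the probability that a walk from $v$ is fatal or opens a nest in the set. Let $a_\sigma$ and $b_\sigma$ be the probabilities that an escape and an excursion into $T$, respectively, open no nest in the set. Conditioning on the first step gives
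\begin{align*}
4u_\sigma&=\tfrac{11}{12}y+\tfrac14u_\sigma+i+\tfrac12j+\tfrac{3-i}3u_\sigma,\\
4a_\sigma&=3-i-\tfrac34j+\tfrac{3-i}3a_\sigma,\\
4b_\sigma&=3+\tfrac{3-i}3b_\sigma,
\end{align*}
so that
\[
u_\sigma=\frac{11y+12i+6j}{33+4i},\qquad
a_\sigma=\frac{36-12i-9j}{36+4i},\qquad
b_\sigma=\frac9{9+i}.
\]
In particular, $u_\varnothing=y/3$ and $a_\varnothing=b_\varnothing=1$. As the set grows, $u_\sigma$ increases while $a_\sigma$ and $b_\sigma$ decrease.

Let $D_0=\varnothing$. Let $D_{n+1}$ be the set of nests that hold a frog which is fatal or opens a nest in $D_n$. These sets increase to a limit $D$, and we write $\sigma(D)$ for its state. The outcome is safe exactly when the frog at $v$ is not fatal and neither it nor any visitor opens a nest in $D$. Those walkers are independent of $D$. So under $H(M)$, Lemma~\ref{lem:replace} gives
\begin{equation}\label{eq:dual}
\Phi_{k,l}(y)\le\E\bigl[(1-u_{\sigma(D)})\,a_{\sigma(D)}^k\,b_{\sigma(D)}^l\bigr].
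\end{equation}

By Poisson thinning, given the types and the past, the nests outside $D_n$ stay outside $D_{n+1}$ independently. Each does so with probability $\exp(-M(u_{\sigma(D_n)}-u_{\sigma(D_{n-1})}))$, where the subtracted term is absent for $n=0$. We may therefore construct $D$ from three standard exponential variables $\xi_w$, independent of each other and of the types, by the rule
\begin{equation}\label{eq:rule}
D_{n+1}=\{w:\xi_w<Mu_{\sigma(D_n)}\}.
\end{equation}

Two simplifications make the dependence on $y$ explicit. First, $u_\sigma-y/3$ is nonincreasing in $y$. Let $\gamma_\sigma$ be its value at $y=9/11$, so that $\gamma_\varnothing=0$ and $\gamma_\sigma$ increases with $\sigma$. Replacing $u_\sigma$ by $y/3+\gamma_\sigma$ in \eqref{eq:rule} can only shrink $D$, and so can only increase the right side of \eqref{eq:dual}. Let $\tau$ be the final state under this modified rule. Second, let $h_\sigma$ be the value of $1-u_\sigma$ at $y=0$. For $\sigma\ne\varnothing$ we have
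\begin{equation}\label{eq:chi}
1-u_\sigma=h_\sigma\Bigl(1-\frac{11y}{33-8i-6j}\Bigr)\le\chi h_\sigma,
\qquad\text{where }\chi=1-\frac{11y}{27}\ge\frac23.
\end{equation}
The values we need are the following.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccccccc}
\sigma&A&B&AA&AB&BB&AAA&AAB&ABB&BBB\\\hline
h_\sigma&\frac{25}{37}&\frac9{11}&\frac{17}{41}&\frac{19}{37}&\frac7{11}&\frac15&\frac{11}{41}&\frac{13}{37}&\frac5{11}\\
a_\sigma&\frac35&\frac34&\frac3{11}&\frac38&\frac12&0&\frac3{44}&\frac3{20}&\frac14\\
b_\sigma&\frac9{10}&1&\frac9{11}&\frac9{10}&1&\frac34&\frac9{11}&\frac9{10}&1\\
\gamma_\sigma&\frac{120}{407}&\frac2{11}&\frac{240}{451}&\frac{186}{407}&\frac4{11}
\end{array}
\]

For $y>0$, set
\[
t=\frac{My}3,\qquad s=e^t-1,\qquad Q=1+s+\frac{s^2}3,\qquad
K=\frac{9\chi s}y=\frac{3M\chi s}t.
\]
Then $e^{3t}-1=3sQ$ and $\P[\tau=\varnothing]=e^{-3t}$. For a function $f$ on nonempty states, define
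\[
\Sigma(f)=\frac{\E[f(\tau);\,\tau\ne\varnothing]}{3se^{-3t}}.
\]
This is linear and monotone in $f$. Let $f_0(\sigma)=h_\sigma b_\sigma$, and let $f_k(\sigma)=h_\sigma a_\sigma^k$ for $k\ge1$.

\begin{lemma}\label{lem:ineq}
For all $M>0$, $y\in(0,\frac9{11}]$ and integers $k\ge0$,
\[
1.001\,\Sigma(f_k)\le\frac{\Theta_kQ}\chi+\frac{0.99}K.
\]
\end{lemma}

The factor $1.001$ is needed only in \S\ref{sec:more}.

\begin{proof}[Proof of Lemma~\ref{lem:boot} assuming Lemma~\ref{lem:ineq}]
The case $y=0$ is trivial. If $M=0$, the frog at $v$ alone gives $\Phi_{k,l}(y)\le1-y/3$, which implies $H(0.003)$.

Let $M>0$. By monotonicity it suffices to treat $(k,l)=(0,1)$ and $(k,l)=(k,0)$ with $k\ge1$. By \eqref{eq:dual}, \eqref{eq:chi} and Lemma~\ref{lem:ineq},
\begin{align}
\Phi_{k,l}(y)&\le e^{-3t}\bigl[1-y/3+3s\chi\,\Sigma(f_k)\bigr]\label{eq:step}\\
&\le e^{-3t}\bigl[1-y/3+\Theta_k(e^{3t}-1)+0.33y\bigr]\notag\\
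&\le\Theta_k+e^{-My}(1-\Theta_k-0.003y)\notag\\
&\le\Theta_k+(1-\Theta_k)e^{-(M+0.003)y}.\notag
\end{align}
This is $H(M+0.003)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ineq}]
We derive a formula for $\Sigma(f)$ and then treat $k\le1$ and $k\ge2$ separately.

\medskip\noindent\emph{A formula for $\Sigma(f)$.}
Write $r_\sigma=e^{-M\gamma_\sigma}$, $\pi_A=2/3$ and $\pi_B=1/3$. In the first round of the modified rule, each nest joins with probability $1-e^{-t}$. The final set is a single nest of type $X$ with probability
\[
3\pi_X(1-e^{-t})(e^{-t}r_X)^2=3se^{-3t}\,\pi_Xr_X^2.
\]
A final set of two nests arises either because both join in the first round, or because one joins in the first round and the other in the second. For an ordered pair of types $X,Y$, these two cases contribute
\[
3\pi_X\pi_Y(1-e^{-t})^2e^{-t}r_{XY}
\qquad\text{and}\qquad
6\pi_X\pi_Y(1-e^{-t})\,e^{-t}(1-r_X)\,e^{-t}r_{XY}.
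\]
Their sum is $3se^{-3t}\,\pi_X\pi_Y\,(s+2-2r_X)\,r_{XY}$.

Let $f^+(\sigma)$ be the mean of $f$ after $\sigma$ is completed to three nests with independent types. Put $\bar f=f^+(\varnothing)$ and $\Delta_\sigma=f(\sigma)-f^+(\sigma)$. Let $\hat\tau$ be the state of all three nests. The event $\tau\ne\varnothing$ is independent of $\hat\tau$ and has probability $3se^{-3t}Q$. The rule never examines the types of the nests it leaves out, so $\E[f(\hat\tau)\mid\tau]=f^+(\tau)$. Writing $f(\tau)=f(\hat\tau)+(f(\tau)-f(\hat\tau))$, we obtain
\begin{equation}\label{eq:formula}
\Sigma(f)=\bar fQ+S_1+S_2+sS_3,
\end{equation}
where
\begin{align*}
S_1&=\tfrac23r_A^2\Delta_A+\tfrac13r_B^2\Delta_B,\\
S_2&=\tfrac89(1-r_A)r_{AA}\Delta_{AA}+\tfrac49(2-r_A-r_B)r_{AB}\Delta_{AB}+\tfrac29(1-r_B)r_{BB}\Delta_{BB},\\
S_3&=\tfrac49r_{AA}\Delta_{AA}+\tfrac49r_{AB}\Delta_{AB}+\tfrac19r_{BB}\Delta_{BB}.
\end{align*}

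Besides the $f_k$, we use the function
\[
f_\infty(\sigma)=h_\sigma\,\mu(a_\sigma),\qquad\text{where }\mu(a)=\tfrac13a\max(4a-1,0).
\]
It vanishes on states with three nests. All of these functions are nonnegative and nonincreasing in $\sigma$, so $0\le\Delta_\sigma\le f(\sigma)$. The table of values above gives the following upper bounds.
\[
\begin{array}{c|cccccc}
f&\bar f&\Delta_A&\Delta_B&\Delta_{AA}&\Delta_{AB}&\Delta_{BB}\\\hline
f_0&0.230&0.409&0.530&0.167&0.211&0.275\\
f_1&0.0241&0.392&0.570&0.107&0.163&0.246\\
f_\infty&0&0.190&0.410&0.004&0.033&0.107
\end{array}
\]

For $\alpha,\beta>0$, calculus gives
\begin{equation}\label{eq:max}
\max_{M\ge0}\,(1-e^{-\alpha M})e^{-\beta M}
=\frac\alpha{\alpha+\beta}\Bigl(\frac\beta{\alpha+\beta}\Bigr)^{\beta/\alpha}.
\end{equation}
Hence $(1-r_A)r_{AA}\le0.161$, $(1-r_A)r_{AB}\le0.182$, $(1-r_B)r_{AB}\le0.123$ and $(1-r_B)r_{BB}\le4/27$. Using also $r_{AA},r_{AB}\le r_{BB}$, we find
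\begin{equation}\label{eq:S23}
\begin{aligned}
S_2&\le0.144\,\Delta_{AA}+0.136\,\Delta_{AB}+0.033\,\Delta_{BB},\\
S_3&\le\tfrac19(4\Delta_{AA}+4\Delta_{AB}+\Delta_{BB})\,r_{BB}.
\end{aligned}
\end{equation}

\medskip\noindent\emph{The cases $k=0$ and $k=1$.}
We have
\begin{equation}\label{eq:exp}
r_A^2\le\frac{0.624}M,\qquad r_B^2=r_{BB}=e^{-4M/11}\le0.07+\frac{0.84}M.
\end{equation}
The first bound follows from $ze^{-z}\le1/e$. The second follows from $z(e^{-z}-0.07)\le0.305$ for $z\ge0$. To check this, note that the left side is decreasing on $[1,\infty)$. On $[0,1]$ it is concave, so it lies below its tangent at $z=0.84$.

Substituting \eqref{eq:S23}, \eqref{eq:exp} and the tabulated bounds gives
\begin{equation}\label{eq:left}
\begin{array}{lll}
k=0:&\bar f+S_1+S_2\le0.305+0.319/M,&\quad\bar f+S_3\le0.244+0.167/M,\\[2pt]
k=1:&\bar f+S_1+S_2\le0.0831+0.323/M,&\quad\bar f+S_3\le0.0345+0.124/M.
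\end{array}
\end{equation}

We next bound the right side of the lemma from below. Note that $\chi=1-11t/(9M)$. Also $t=\log(1+s)\ge s/(1+s/2)$, and hence $tQ\ge s$. Together with $1/z\ge2-z$ for $z>0$, these facts give
\[
\frac Q\chi\ge Q+\frac{11s}{9M},\qquad
\frac t{s\chi}\ge2-\frac{s\chi}t\ge1+s\Bigl(\frac{11}{9M}-\frac12\Bigr).
\]
Therefore
\[
\frac{\Theta_kQ}\chi+\frac{0.99}K\ge
\Theta_kQ+\frac{0.33}M+s\Bigl(\frac{11\Theta_k/9-0.165}M+\frac{0.4}{M^2}\Bigr).
\]
Compare this with \eqref{eq:formula} as a polynomial in $s$. The coefficients of $s^2$ are in the right order because $1.001\bar f\le\Theta_k$. It remains to check that
\begin{align*}
1.001(\bar f+S_1+S_2)&\le\Theta_k+\frac{0.33}M,\\
1.001(\bar f+S_3)&\le\Theta_k+\frac{11\Theta_k/9-0.165}M+\frac{0.4}{M^2}.
\end{align*}
Recall that $\Theta_0=1/3$ and $\Theta_1=1/12$. The first inequality for both values of $k$, and the second for $k=0$, follow from \eqref{eq:left} term by term. For $k=1$, the right side of the second inequality exceeds the left by at least
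\[
0.048-\frac{0.188}M+\frac{0.4}{M^2}.
\]
This is positive because $0.188^2<4\cdot0.048\cdot0.4$.

\medskip\noindent\emph{Two estimates for $k\ge2$.}
Put $x=4^{-k}$, so that $\Theta_k=x/3$. We claim that
\begin{equation}\label{eq:chord}
f_k\le4xf_1+(1-4x)f_\infty.
\end{equation}
This is clear at states with $a_\sigma\le1/4$. For $1/4<a\le1$ it follows from
\[
a^k-4xa=a\bigl(a-\tfrac14\bigr)\sum_{n=0}^{k-2}a^{k-2-n}4^{-n}\le(1-4x)\mu(a).
\]

We also claim that, for all $M$ and $y$,
\begin{equation}\label{eq:Kr}
Kr_A^2\le1.88,\qquad Kr_B^2\le3.47.
\end{equation}
For $X\in\{A,B\}$, put $c=2\gamma_X$ and $z=y/(3c)$. Apply \eqref{eq:max} with $\alpha=y/3$ and $\beta=c-y/3$ to get
\[
Kr_X^2\le\frac3c\,\chi\,(1-z)^{1/z-1}
=\frac3{ec}\exp\biggl(\,\sum_{n\ge1}\frac{z^n}n\Bigl[\frac1{n+1}-\Bigl(\frac{11c}9\Bigr)^n\Bigr]\biggr).
\]
For $X=B$ we have $11c/9=4/9$ and $z\le3/4$. All the coefficients of the series are positive, so the bound is largest at $z=3/4$. There it equals $\frac{11}2\,4^{-1/3}<3.47$. For $X=A$ we have $11c/9>0.72$ and $z<0.47$. The series is then at most $-0.22z+z^2/(6(1-z))<0$, and $3/(ec)<1.88$. This proves \eqref{eq:Kr}. Consequently,
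\begin{equation}\label{eq:single}
K\bigl(\tfrac23r_A^2f_\infty(A)+\tfrac13r_B^2f_\infty(B)\bigr)
\le\tfrac23(1.88)(0.190)+\tfrac13(3.47)(0.410)\le0.713.
\end{equation}

\medskip\noindent\emph{The case $k\ge2$ and $M\le11/3$.}
For fixed $y$, the quantity $K$ increases with $M$. At $M=11/3$ it equals $11(1-t/3)(e^t-1)/t$ with $t\le1$. The logarithmic derivative of this expression in $t$ is at least $1/2-1/(3-t)\ge0$. Hence
\[
K\le\tfrac{22}3(e-1)\le12.61.
\]
Next, $sr_{BB}\le(e^{3M/11}-1)e^{-4M/11}$. The right side increases on $[0,11/3]$, so
\[
sr_{BB}\le(e-1)e^{-4/3}\le0.453.
\]
For $f=f_\infty$, \eqref{eq:S23} now gives
\[
S_2+sS_3\le0.0086+0.0284\cdot0.453\le0.0215.
\]
By \eqref{eq:formula} and \eqref{eq:single},
\[
K\,\Sigma(f_\infty)\le0.713+12.61\cdot0.0215\le0.985,
\]
and so $1.001\,\Sigma(f_\infty)\le0.99/K$. Since $4x\Theta_1=\Theta_k$, the lemma follows from this bound, the case $k=1$, and \eqref{eq:chord}.

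\medskip\noindent\emph{The case $k\ge2$ and $M\ge11/3$.}
In this range,
\[
r_A^2\le0.116,\qquad r_B^2=r_{BB}\le0.264,\qquad
r_{AA}\le0.54\,r_{BB},\qquad r_{AB}\le0.72\,r_{BB}.
\]
We bound the terms of \eqref{eq:formula} for $f=f_k$, using $\Delta_\sigma\le f_k(\sigma)$.

States with three nests have $a_\sigma\le1/4$, so $f_k\le16xf_2$ on them. This gives
\[
\bar f_k\le16x\Bigl(\tfrac{12}{27}\cdot\tfrac{11}{41}\bigl(\tfrac3{44}\bigr)^2
+\tfrac6{27}\cdot\tfrac{13}{37}\bigl(\tfrac3{20}\bigr)^2
+\tfrac1{27}\cdot\tfrac5{11}\bigl(\tfrac14\bigr)^2\Bigr)\le0.054\,x.
\]

For states with one nest we use \eqref{eq:chord}. The function $4(f_1-f_\infty)$ equals $32/37$ at $A$ and $9/11$ at $B$. Together with \eqref{eq:single}, this gives
\[
S_1\le\frac{0.713}K+x\bigl(\tfrac23\cdot\tfrac{32}{37}\,r_A^2+\tfrac13\cdot\tfrac9{11}\,r_B^2\bigr)
\le\frac{0.713}K+0.139\,x.
\]

States with two nests have $a_\sigma\le1/2$, so $f_k\le4\sqrt x\,f_2$ on them. The values of $f_2$ at $AA$, $AB$ and $BB$ are at most $0.031$, $0.073$ and $0.160$. Hence $S_3\le0.2\sqrt x\,r_{BB}$. Since $S_2\le2S_3$, the arithmetic-geometric mean inequality and \eqref{eq:Kr} give
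\[
S_2+sS_3\le0.2(s+2)\sqrt x\,r_{BB}
\le0.035(s+2)^2x+\tfrac27r_{BB}^2
\le0.035(s+2)^2x+\frac{0.262}K.
\]

Finally, $0.139+0.035(s+2)^2\le0.279\,Q$. Adding the three bounds yields
\[
\Sigma(f_k)\le0.333\,xQ+\frac{0.975}K.
\]
We have $1.001\cdot0.333<1/3$, $1.001\cdot0.975<0.99$ and $\chi\le1$. This proves the last case.
\end{proof}

\section{Extensions of the argument}\label{sec:more}

By \cite{JR}, no lower bound on the mean number of frogs per vertex implies recurrence. On the ternary tree, a bound on a single value of the generating function does.

\begin{theorem}\label{thm:general}
Let the numbers of sleeping frogs be i.i.d.\ with probability generating function $G$. If
\[
G\bigl(\tfrac2{15}\bigr)\le\tfrac2{15}+10^{-4},
\]
then the frog model is almost surely recurrent on the ternary tree and on the $4$-regular tree.
\end{theorem}

The condition holds when each vertex carries one frog with probability $0.9999$ and none otherwise. Recurrence on the ternary tree therefore persists at densities strictly below one. The condition also holds for the Poisson distribution with mean at least $2.33$.

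\begin{proof}
Define the basic model with the new initial condition. The proof of Lemma~\ref{lem:replace} applies unchanged once the numbers of frogs outside $T_w$ are included in $\mathcal G$. In \eqref{eq:dual}, the factor $1-u_\sigma$ contributed by the frog at $v$ becomes $G(1-u_\sigma)$, which is still nonincreasing in $\sigma$.

Since $G$ is convex and $G(1)=1$,
\[
G(z)\le z+\tfrac{15}{13}\,10^{-4}\,(1-z)\qquad\text{for }z\in[\tfrac2{15},1].
\]
In particular, $G(1-y/3)\le1-0.333y$. This gives the step from $M=0$.

For $\sigma\ne\varnothing$ we have $\chi h_\sigma\ge\frac23\cdot\frac15=\frac2{15}$. By \eqref{eq:chi},
\[
G(1-u_\sigma)\le G(\chi h_\sigma)\le\chi h_\sigma+10^{-4}\le1.001\,\chi h_\sigma.
\]
So \eqref{eq:step} is replaced by
\[
\Phi_{k,l}(y)\le e^{-3t}\bigl[1-0.333y+3s\chi\cdot1.001\,\Sigma(f_k)\bigr].
\]
By Lemma~\ref{lem:ineq}, this is again at most $\Theta_k+e^{-My}(1-\Theta_k-0.003y)$. Thus Lemma~\ref{lem:boot} holds for the new initial condition.

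The deduction of Theorem~\ref{thm:main} from Lemma~\ref{lem:boot} goes through once the numbers of frogs at depth less than $n$ are included in $\mathcal F_n$. It used only that every nonroot vertex has three children, so it applies to both trees.
\end{proof}

\end{document}
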